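\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Polynomial patterns in $\R$]{Polynomial patterns in $\R$: power bounds and sets of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a subset of $[0,N]$ of density $\eps$ contains $x,x+P_1(t),\dots,x+P_k(t)$ with $t\ge\eps^CN^{1/d}$, where $d$ is the largest degree, if the polynomials have distinct degrees and vanish to distinct orders at the origin. Under the second condition alone, every Borel set of Hausdorff dimension close to $1$ contains such a pattern. For two polynomials we determine when these conclusions hold, and prove a quasipolynomial bound in the remaining cases.
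\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $P_1,\dots,P_k$ be integer polynomials without constant term. Bergelson and Leibman \cite{BL} proved that every set of integers of positive upper density contains a pattern
\begin{equation}\label{pattern}
x,\ x+P_1(t),\ \dots,\ x+P_k(t)
\end{equation}
with $t\ne0$. For distinct degrees, effective bounds are due to Peluse and Prendiville \cite{PP} and Peluse \cite{Pel20}.

On the real line the question is how large $t$ can be taken. From now on $\PP=(P_0,\dots,P_k)$ is a family of distinct real polynomials with $P_0=0$ and $P_i(0)=0$, and $d$ is their largest degree. For $0<\eps\le1/2$, let $\delta(\eps)$ be the supremum of the numbers $\delta$ such that, for all $N\ge1$, every measurable $S\subset[0,N]$ with $|S|\ge\eps N$ contains \eqref{pattern} with $t>\delta N^{1/d}$. Bourgain \cite{Bou} showed that $\delta(\eps)>0$ for the pair $t,t^d$, and Durcik, Guo and Roos \cite{DGR} treated $t,P(t)$. For any two polynomials of different degrees, Chen, Guo and Li \cite{CGL} obtained
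\[
\delta(\eps)\ge\exp(-\exp(c\eps^{-6})).
\]
Krause, Mirek, Peluse and Wright \cite{KMPW} allowed any number of polynomials of distinct degrees. They found patterns with $|t|\ge\eps^{C\eps^{-2k-2}}N^{1/d}$ when $N\ge\eps^{-C'\eps^{-2k-2}}$. Related gap estimates for corners in the plane appear in \cite{CDR,HL}.

We replace these bounds by a power of $\eps$. Say that $\PP$ is \emph{separated at $\infty$} if, for some $b$, the $k$ polynomials $P_i-P_b$ ($i\ne b$) have distinct degrees. Say that it is \emph{separated at $0$} if, for some $b$, they vanish to distinct orders at the origin.

\begin{theorem}\label{thm1}
Suppose that $\PP$ is separated at $\infty$. There is $C=C(\PP)$ with the following property. If $0<\eps\le1/2$, $N\ge\eps^{-C}$, and $S\subset[0,N]$ is measurable with $|S|\ge\eps N$, then for some $r$ with $\eps^CN^{1/d}\le r\le N^{1/d}/2$,
\begin{equation}\label{count}
\bigl|\{(x,t):\ r\le t\le2r,\ x+P_i(t)\in S\text{ for }0\le i\le k\}\bigr|\ge C^{-1}\eps^{k+1}Nr.
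\end{equation}
If $\PP$ is also separated at $0$, this holds for all $N\ge1$, and so $\delta(\eps)\ge\eps^C$.
\end{theorem}

Both hypotheses hold for $t,t^2,\dots,t^k$. The set $S=[0,\eps N]$ shows that $\delta(\eps)\lesssim\eps^{1/d}$, so the bound is optimal apart from the value of $C$.

Here is the plan of the proof. Bourgain's argument looks for a scale at which $S$ is uniform up to an error $\eps^{O(1)}$, and may have to try $\eps^{-O(1)}$ scales. We normalize $\one_S$ to be a probability measure $\mu$ and use its entropy, which is at most $\log(1/\eps)$. Among $O(\log(1/\eps))$ consecutive dyadic values of $r$ there is one such that $\mu$ satisfies a strong Frostman condition below each of the $k$ lengths $|P_i(r)|$. The use of entropy is in the spirit of Hochman and Shmerkin \cite{HS}. See Section \ref{sec2}.

The lengths $|P_i(r)|$ are far apart, and we cannot afford to lose any power of their ratios. We therefore need a smoothing inequality that is uniform in $r$ and holds with $\mu$ in place of Lebesgue measure. The second requirement is reduced to the first in Section \ref{sec3}, by copying the worst part of $\mu$ across the scales that we do not control. For moderate frequencies the uniform inequality is proved by induction on $k$. One short shift in $t$ removes a function and leads to a sublevel set problem with a triangular structure (Sections \ref{sec4} and \ref{sec5}). Linearizing in $t$ and passing to sublevel sets is a strategy of Christ, Durcik and Roos \cite{CDR}. For very high frequencies a loss is harmless, and we use Peluse's degree lowering \cite{Pel19,PP}, whose real versions appear in \cite{KMPW,DR,Hong}. See Section \ref{sec6}.

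The same argument applies to fractal sets.

\begin{theorem}\label{thm2}
Suppose that $\PP$ is separated at $0$. There is $\eta=\eta(\PP)>0$ such that every Borel set $E\subset\R$ with $\dim_HE>1-\eta$ contains \eqref{pattern} for arbitrarily small $t>0$.
\end{theorem}

Keleti \cite{Kel} showed that full dimension does not force three-term arithmetic progressions. {\L}aba and Pramanik \cite{LP} found them under a Fourier decay hypothesis, and such a hypothesis is also used for nonlinear triples in \cite{FGP} and \cite[Theorem 1.2]{CGL}. Krause \cite{Kra} instead assumed quantitative largeness at the unit scale. Kuca, Orponen and Sahlsten \cite{KOS} found two-point parabolic patterns in the plane from dimension alone. Zhu \cite{Zhu} and Choudhary, Liang and Shen \cite{CLS} adapted their method to triples in $\R$. That method rescales the set and hence changes the curve: the pattern obtained from dimension alone in \cite{CLS} is $x,x-t,x-\lambda^{-1}\gamma(\lambda t)$, with $\lambda$ depending on $E$. Hong \cite{Hong} treated longer patterns in periodic sets and asked about the general case. In Theorem \ref{thm2} the pattern is prescribed and its length is arbitrary.

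For $k=2$ the separation hypotheses are necessary. In (i) and (ii) below we exclude common positive zeros, since these give trivial patterns.

\begin{theorem}\label{thm3}
Let $k=2$, and let $P_1,P_2$ be linearly independent. In {\rm(i)} and {\rm(ii)} assume that they have no common positive zero.
\begin{itemize}
\item[(i)] If $\PP$ is not separated at $0$, some compact set of Hausdorff dimension $1$ contains no pattern \eqref{pattern} with $t>0$.
\item[(ii)] If separation fails at $0$ or at $\infty$, then $\delta(\eps)\lesssim_B\eps^B$ for every $B$.
\item[(iii)] In all cases $\delta(\eps)\ge\exp(-C\log^C(2/\eps))$, with $C=C(\PP)$.
\end{itemize}
\end{theorem}

Thus the bound of \cite{CGL} becomes polynomial for $t,t^2$, while for $t,2t+t^2$ it becomes quasipolynomial and cannot be polynomial. We do not determine the best exponents in these theorems. For $k\ge3$ we do not know the exact class of families that admit a power bound.

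\medskip

{\it Notations.} The positive constants $c,C$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $\PP$ unless we say otherwise, and may change from line to line. We put $e(x)=e^{2\pi ix}$ and write $\fint$ for an average. The family of half-open dyadic intervals of length $2^{-n}$ is $\D_n$, the one containing $x$ is $I_n(x)$, and $\E_nf(x)=\fint_{I_n(x)}f$. A bounded function has \emph{frequency at most $\Omega$} if its Fourier transform is supported in $|\xi|\le\Omega$. It has \emph{frequency about $\Omega$} if the support lies in $\Omega/4\le|\xi|\le\Omega$. We denote by $\Pi^\Omega$ the Fourier multiplier $\phi_0(\xi/\Omega)$, where $\phi_0$ is smooth, equal to $1$ on $[-1/2,1/2]$ and supported in $[-1,1]$.

\section{Reduction of Theorem \ref{thm1}}\label{sec2}

Let $\star\in\{0,\infty\}$ be a point at which $\PP$ is separated. After the substitution $x\mapsto x-P_b(t)$ we may assume that $b=0$. Let $d_i$ be the order of vanishing of $P_i$ if $\star=0$, and its degree if $\star=\infty$. Fix large integers $a_0$ and then $l_0$. An integer $l$ is \emph{permitted} if $l\ge l_0$ in the case $\star=0$, or $l\le-l_0$ in the case $\star=\infty$. For such $l$ put
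\[
r=2^{-l},\quad R=2^{|l|},\quad n_i=d_il-a_0,\quad L_i=2^{-n_i},\quad p_i(s)=P_i(rs)/L_i.
\]
Number the polynomials so that $L_1<\dots<L_k$. There are fixed nonzero multiples $\pi_i$ of $s^{d_i}$ such that
\begin{equation}\label{scales}
RL_i\le L_{i+1},\qquad L_k\le R^dL_1,\qquad\|p_i-\pi_i\|_{C^2[0,3]}\lesssim R^{-1}.
\end{equation}
On $[1,2]$ we have $|p_i'|\asymp1$, and $|p_i|<1/4$ by the choice of $a_0$. For an interval $J\subset[1,2]$ and $f=(f_1,\dots,f_k)$ let
\[
A_Jf(x)=\int_J\prod_{i=1}^kf_i(x+L_ip_i(s))\,ds,\qquad A=A_{[1,2]}.
\]
Let $\MM$ be the set of $x$ that lie in the (half-open) middle half of $I_{n_i}(x)$ for every $i$. If $x\in\MM$, then $x+L_ip_i(s)\in I_{n_i}(x)$ for $s\in[1,2]$.

The following estimate is the core of the paper. Its constants do not depend on $l$.

\begin{proposition}\label{weighted}
Let $l$ be permitted, $\mu$ a probability measure, $\beta>0$, and $G$ a Borel set such that
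\begin{equation}\label{regular}
\mu(I_{n_i+m}(x))\le e^{\beta m}2^{-m}\mu(I_{n_i}(x))\qquad(x\in G,\ m\ge0,\ 1\le i\le k).
\end{equation}
Let $m\ge1$. Suppose that $|f_i|\le1$, that each $f_i$ is constant on the intervals of $\D_{n_i+m+1}$, and that $\E_{n_j+m}f_j=0$ for some $j$. Then
\[
\int_{G\cap\MM}|Af|\,d\mu\lesssim e^{C\beta m}2^{-cm}.
\]
\end{proposition}

Its proof occupies Sections \ref{sec3}--\ref{sec6}. Here we deduce Theorem \ref{thm1} from it. Let $\mu$ be a probability measure on $[0,N)$, where $N=2^{-n_*}\ge1$ is a power of two, and put
\[
\rho_n(x)=2^nN\mu(I_n(x))\qquad(n\ge n_*).
\]
For $\beta>0$ let $B_n$ be the set of $x$ such that $\rho_n(x)<\beta$, or $\rho_{n+m}(x)>e^{\beta m}\rho_n(x)$ for some $m\ge1$.

\begin{lemma}\label{entropy}
Let $\beta$ be sufficiently small in terms of $d$, and let $T\ge\beta^{-4}$ and $n^0\ge n_*$ be integers. If
\begin{equation}\label{growth}
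\rho_{n^0+m}\le\exp(\beta^4(T+m))\qquad\text{for all }m\ge0,
\end{equation}
then $\sum_{n^0\le n<n^0+dT}\mu(B_n)\lesssim\beta T$.
\end{lemma}

\begin{proof}
Clearly $\mu\{\rho_n<\beta\}\le\beta$. For $n$ in the stated range and $m\ge T$, \eqref{growth} gives $\rho_{n+m}\le e^{(d+2)\beta^4m}\le\beta e^{\beta m}$. So only $m<T$ needs attention.

Put $b_n=\log^+(\rho_{n+1}/\rho_n)$ and $h_n=\int\log(\rho_{n+1}/\rho_n)\,d\mu$. Suppose that the halves of an interval of $\D_n$ carry the proportions $(1\pm u)/2$ of its mass, where $0\le u\le1$. On that interval $b_n\le u$, and the $\mu$-average of $\log(\rho_{n+1}/\rho_n)$ is at least $u^2/2$. Hence $(\int b_n\,d\mu)^2\le2h_n$. Jensen's inequality gives $\int\log\rho_{n^0}\,d\mu\ge0$. So, summing over $n^0\le n<n^0+(d+1)T$,
\[
\sum_nh_n\le(d+2)\beta^4T,\qquad\sum_n\int b_n\,d\mu\lesssim\beta^2T.
\]
Fix $x$. By the weak type inequality for the discrete Hardy--Littlewood maximal function, there are $O(\beta^{-1}\sum_nb_n(x))$ values $n\in[n^0,n^0+dT)$ such that $b_n(x)+\dots+b_{n+m-1}(x)>\beta m$ for some $m<T$. Integrate this bound against $\mu$.
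\end{proof}

\begin{proposition}\label{positive}
There is $\beta=\beta(\PP)>0$ with the following property. Let $T\ge\beta^{-4}$, and let all $l\in[l_*,l_*+T)$ be permitted. Suppose that, for each $i$, the integer $n^0=d_il_*-a_0$ is at least $n_*$ and satisfies \eqref{growth}. Then for some $l\in[l_*,l_*+T)$ and all large $m$,
\begin{equation}\label{lower}
\int A(\rho_{n_1+m},\dots,\rho_{n_k+m})\,d\mu\gtrsim1.
\end{equation}
\end{proposition}

\begin{proof}
Until $\beta$ is chosen, constants are independent of it. By Lemma \ref{entropy} and averaging in $l$, we can choose $l$ so that $G=[0,N)\setminus\bigcup_iB_{n_i}$ has $\mu(G^c)\lesssim\beta$. This set satisfies \eqref{regular}. Define
\[
f_{i,m}(y)=\frac{2^m\mu(G\cap I_{n_i+m}(y))}{\mu(I_{n_i}(y))},\qquad\Lambda_m=\int_{G\cap\MM}A(f_{1,m},\dots,f_{k,m})\,d\mu,
\]
with $0/0=0$. Then $\E_{n_i+m}f_{i,m+1}=f_{i,m}$, and by the definition of $G$,
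\begin{equation}\label{fim}
0\le f_{i,m}\le\min\{e^{\beta m},\beta^{-1}\rho_{n_i+m}\}.
\end{equation}
Change one function at a time and apply Proposition \ref{weighted}. For small $\beta$ and $m\ge1$ this gives
\begin{equation}\label{increment}
|\Lambda_{m+1}-\Lambda_m|\lesssim e^{C\beta m}2^{-cm}\le2^{-cm/2}.
\end{equation}

Next we bound $\mu(\MM)$ from below. Let $\MM_i$ be the set of $x$ lying in the middle half of $I_{n_j}(x)$ for all $j\ge i$, with $\MM_{k+1}=\R$. The set $\MM_{i+1}$ is a union of intervals $I\in\D_{n_i}$. By \eqref{regular}, the part of $G$ in the two outer quarters of $I$ has mass at most $\frac12e^{2\beta}\mu(I)\le\frac23\mu(I)$. Thus $\mu(\MM_i)\ge\frac13\mu(\MM_{i+1})-\mu(G^c)$, and $\mu(G\cap\MM)\ge3^{-k}-C\beta$.

Suppose that $m\ge1$ and $\beta m\le1$. The identity $|1-f|=1-f+2(f-1)^+$ and \eqref{fim} give
\begin{equation}\label{flat}
\fint_I|1-f_{i,m}|\lesssim\beta m+\mu(I\setminus G)/\mu(I)\qquad(I\in\D_{n_i},\ \mu(I)>0).
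\end{equation}
For $x\in\MM\cap I$, the integral $\int_1^2|1-f_{i,m}(x+L_ip_i(s))|\,ds$ is at most a constant times the left side. Integrating in $x$, we get $\Lambda_m\ge3^{-k}-C\beta m$.

Choose $m_0$ so that the bounds \eqref{increment} for $m\ge m_0$ add up to at most $3^{-k-1}$. Then choose $\beta$ so that $\Lambda_{m_0}\ge2\cdot3^{-k-1}$. It follows that $\Lambda_m\ge3^{-k-1}$ for all $m\ge m_0$, and \eqref{lower} follows from \eqref{fim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Increase $N$ to the next power of two, so that $|S|\ge\eps N/2$. Take $d\mu=|S|^{-1}\one_S\,dx$. Then $\rho_n=(N/|S|)\E_n\one_S\le2/\eps$, so \eqref{growth} holds for every $n^0\ge n_*$ with $T=\lceil\beta^{-4}\log(2/\eps)\rceil$. By dominated convergence, \eqref{lower} implies \eqref{count} with $r=2^{-l}$.

For $\star=\infty$ take $l_*=\lceil n_*/d\rceil+a_0+2$. If $N\ge\eps^{-C}$, all $l\in[l_*,l_*+T)$ are permitted, $d_il_*-a_0\ge n_*$, and $\eps^CN^{1/d}\le r\le N^{1/d}/4$. For $\star=0$ take $l_*=l_0+a_0$. This works for every $N\ge1$ and gives $\eps^C\le r\le1/2$. When $N\le\eps^{-C}$, such an $r$ is in the required range after we enlarge the constant.
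\end{proof}

\section{Reduction of Proposition \ref{weighted}}\label{sec3}

We shall deduce Proposition \ref{weighted} from an estimate for Lebesgue measure. In this estimate $a_0$ may be any fixed integer, and $l_0$ may depend on it.

\begin{proposition}\label{uniform}
Let $l$ be permitted, $J\subset[1,2]$ an interval and $m\ge0$. If $|f_i|\le1$ and $\E_{n_j+m}f_j=0$ for some $j$, then
\[
\fint_I|A_Jf|\,dx\lesssim2^{-cm}
\]
for every interval $I$ of length $L_k$.
\end{proposition}

\begin{remark}
For large $r$ and frequencies up to a small power of $r$, estimates of this kind are proved in \cite{KMPW,KMPWW}. Becker and Krause \cite{BK} use scaling to reach all scales for monomials. Proposition \ref{uniform} covers all frequencies, for small as well as large $r$, without homogeneity.
\end{remark}

\subsection{Removing the measure}
Let $f,m,\mu,G$ be as in Proposition \ref{weighted}. Let $x^{(i)}$ be the left endpoint of $I_{n_i+2m}(x)$, and put
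\[
B_f(x)=\one_\MM(x)\Bigl|\int_1^2\prod_if_i(x^{(i)}+L_ip_i(s))\,ds\Bigr|.
\]
Moving $x$ by at most $4^{-m}L_i$ changes $f_i(x+L_ip_i(s))$ only for a set of $s$ of measure $O(2^{-m})$. Hence
\begin{equation}\label{Bf}
B_f=\one_\MM|Af|+O(2^{-m}).
\end{equation}
Also $B_f$ is constant on the intervals of $\D_{n_1+2m}$. It suffices to prove that
\begin{equation}\label{goal}
\int_{G\cap I}B_f\,d\mu\lesssim e^{C\beta m}2^{-cm}\mu(I)\qquad(I\in\D_{n_k}).
\end{equation}

If $2m\ge|l|$, then $n_1+2m-n_k\le(2d+2)m$. By \eqref{regular}, $\mu(G\cap K)\le e^{C\beta m}\mu(I)|K|/|I|$ for all $K\in\D_{n_1+2m}$ inside $I$. So \eqref{goal} follows from \eqref{Bf} and Proposition \ref{uniform}.

Now let $2m<|l|$, so that $n_i+2m<n_{i-1}$ for $i\ge2$. We assign values $V$ to dyadic intervals, going from fine scales to coarse ones.
\begin{itemize}
\item For $K\in\D_{n_1+2m}$, $V(K)$ is the value of $B_f$ on $K$.
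\item For $I\in\D_{n_i}$, $V(I)$ is the mean of $V$ over the subintervals of $I$ in $\D_{n_i+2m}$.
\item For $K\in\D_{n_i+2m}$ with $i\ge2$, $V(K)$ is the maximum of $V$ over the subintervals of $K$ in $\D_{n_{i-1}}$. We let $K^*$ be a subinterval attaining it.
\end{itemize}
A subinterval $K\in\D_{n_i+2m}$ of $I\in\D_{n_i}$ either misses $G$ or has $\mu(K)\le e^{2\beta m}4^{-m}\mu(I)$. Induction on $i$ therefore gives
\begin{equation}\label{V}
\int_{G\cap I}B_f\,d\mu\le e^{2i\beta m}V(I)\mu(I)\qquad(I\in\D_{n_i}).
\end{equation}

We show that $V(I)$, for $I\in\D_{n_k}$, is a Lebesgue average for other functions. Define maps $\Phi_i$ that translate each interval of $\D_{n_i}$ onto an interval of $\D_{n_i}$. Let $\Phi_k$ be the identity. Given $\Phi_i$, let $\Phi_{i-1}$ translate $I\in\D_{n_{i-1}}$ onto $(\Phi_iK)^*$, where $I\subset K\in\D_{n_i+2m}$. Induction on $i$ shows that $V(\Phi_iI)=\fint_IB_f\circ\Phi_1$ for $I\in\D_{n_i}$.

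The points $\Phi_1x$ and $\Phi_ix$ lie in the same interval of $\D_{n_i+2m}$. Hence $\Phi_1x\in\MM$ exactly when $x\in\MM$, and in that case
\[
(\Phi_1x)^{(i)}+L_ip_i(s)=\Phi_i\bigl(x^{(i)}+L_ip_i(s)\bigr).
\]
Thus $B_f\circ\Phi_1=B_{\tilde f}$, where $\tilde f_i=f_i\circ\Phi_i$. The functions $\tilde f_i$ satisfy the same hypotheses as the $f_i$. By \eqref{Bf} and Proposition \ref{uniform}, $V(I)=\fint_IB_{\tilde f}\lesssim2^{-cm}$ for $I\in\D_{n_k}$. With \eqref{V}, this proves \eqref{goal}.

\subsection{Passing to a single frequency}
We prove Proposition \ref{uniform} by induction on $k$. Put $\lambda_0=2^{m/2}$. Since $f_j$ has a primitive bounded by $2^{-m}L_j$, we have $\|\Pi^{\lambda_0/L_j}f_j\|_\infty\lesssim2^{-m/2}$. Apply $A_J$ to the functions $\Pi^{\lambda/L_i}f_i$ and telescope over $\lambda=\lambda_0,2\lambda_0,4\lambda_0,\dots$, changing one function at a time. This reduces the proposition to the following claim for $\lambda\ge1$:

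\emph{If $|f_i|\le1$, each $f_i$ has frequency at most $\lambda/L_i$, and some $f_j$ has frequency about $\lambda/L_j$, then}
\begin{equation}\label{single}
\fint_I|A_Jf|\,dx\lesssim\lambda^{-c}.
\end{equation}
Section \ref{sec6} proves this for $\lambda>R^{C_0}$, for a suitable $C_0$. Section \ref{sec5} proves it for $\lambda\le R^{C_0}$, whatever the value of $C_0$.

We record two tools. Let $\chi_H(h)=H^{-1}(1-|h|/H)^+$, so that $0\le\widehat{\chi_H}(\xi)\le\min\{1,(H\xi)^{-2}\}$. Suppose that $|g|\le1$, $|J|\lesssim1$ and $H\le1$. Averaging over shifts in $[0,H]$ and applying Cauchy--Schwarz gives van der Corput's inequality
\begin{equation}\label{vdc}
\Bigl|\int_Jg\Bigr|^2\le C\operatorname{Re}\int\chi_H(h)\int_Jg(s)\overline{g(s+h)}\,ds\,dh+CH.
\end{equation}

\begin{lemma}\label{spectrum}
Let $|f|\le1$ have frequency at most $\Omega$, and let $K$ be an interval. There is a positive measure $\mm$ of mass at most $1$, supported in $|\xi|\le4\Omega$, such that for all $z$,
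\[
\fint_Kf(y)\overline{f(y+z)}\,dy=\int e(-\xi z)\,d\mm(\xi)+O\Bigl(\frac{|z|+\Omega^{-1}}{|K|}\Bigr).
\]
If $f$ has frequency about $\Omega$, we may also take $\mm$ supported in $|\xi|\ge\Omega/16$.
\end{lemma}

\begin{proof}
By Plancherel's theorem the formula holds for $|K|^{-1}|\widehat{f\one_K}|^2\,d\xi$. For $\Omega'\asymp\Omega$,
\[
|\Pi^{\Omega'}(f\one_K)-\one_K\Pi^{\Omega'}f|(y)\lesssim(1+\Omega\operatorname{dist}(y,\partial K))^{-1},
\]
and the square of this function has integral $O(\Omega^{-1})$. We have $\Pi^{4\Omega}f=f$, and in the second case $\Pi^{\Omega/8}f=0$. So the unwanted frequencies carry mass $O((\Omega|K|)^{-1})$, and we remove them.
\end{proof}

\section{A sublevel set estimate}\label{sec4}

Consider points $(x_1,\dots,x_m,s)\in[0,1]^m\times[1,2]$, where $m\le k$. A system of real measurable functions $U_1,\dots,U_m$ is \emph{triangular} if $U_i$ depends only on
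\[
x_i+\pi_i(s),\ x_{i+1},\ \dots,\ x_m.
\]

\begin{proposition}\label{sublevel}
Let $U_1,\dots,U_k$ be triangular, and suppose that $|U_j|\ge T\ge1$ everywhere for some $j$. Then the set where $|\sum_i\pi_i'(s)U_i|\le1$ has measure $O(T^{-c})$.
\end{proposition}

We use a standard fact. Let $\mathcal B\subset\R^n$ be compact and convex with nonempty interior. Fix a finite-dimensional normed space of real-analytic functions on a connected neighbourhood of $\mathcal B$. For nonzero $\phi$ in this space,
\begin{equation}\label{analytic}
|\{y\in\mathcal B:|\phi(y)|\le\epsilon\|\phi\|\}|\lesssim\epsilon^c.
\end{equation}
Indeed, by compactness, at each point some derivative of bounded order has size $\gtrsim\|\phi\|$, and van der Corput's sublevel set estimate applies locally (see \cite{CCW}).

\begin{lemma}\label{triangular}
Let $0<\delta\le1/2$, let $U_1,\dots,U_m$ be triangular, and let $W(s)$ be measurable. Suppose that $|W(s)+\sum_i\pi_i'(s)U_i|\le1$ on a set $E$ of measure at least $\delta$. Then there is $z\in\R^m$ such that $\max_i|U_i-z_i|\le\delta^{-C}$ on a subset of $E$ of measure at least $\delta^C$.
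\end{lemma}

\begin{proof}
In this proof a set is \emph{large} if its measure is at least $\delta^C$, and $\approx$ denotes equality up to $\delta^{-C}$. We use induction on $m$, the case $m=0$ being empty.

Write $x=x_m$. For a large set of $x$ the slice of $E$ is large. On each such slice apply the induction hypothesis, with $W+\pi_m'U_m$ in place of $W$. We obtain $z(x)\in\R^{m-1}$ and a large set $E_1\subset E$ on which $U_i\approx z_i(x)$ for $i<m$. We can take $z$ measurable by choosing the first suitable vector in an enumeration of $\Z^{m-1}$.

Use $v=\pi_m(s)$ in place of $s$. It ranges over a compact interval $\mathcal V$ not containing $0$. The pairs $(x,v)$ over which $E_1$ has a large fibre form a large set $F$. Dividing by $\pi_m'(s)$, we find that on $F$
\begin{equation}\label{relation}
W_1(v)+U_m(x+v)+z(x)\cdot q(v)\approx0.
\end{equation}
Here $q_i=\pi_i'/\pi_m'$ is a nonzero multiple of $|v|^{\beta_i}$, and the exponents $\beta_i=d_i/d_m-1$, $i<m$, are distinct and nonzero.

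Apply Cauchy--Schwarz twice, first with $v$ fixed and then with $x+v$ fixed. For a large set of $(x,x',v,b)$, the four points
\[
(x,v),\quad(x',v),\quad(x+b,v-b),\quad(x'+b,v-b)
\]
lie in $F$. In the alternating sum of \eqref{relation} over these points, $W_1$ and $U_m$ cancel. With $\alpha=z(x)-z(x')$, we are left with
\begin{equation}\label{four}
\alpha\cdot q(v)\approx(z(x+b)-z(x'+b))\cdot q(v-b).
\end{equation}
For a large set of $(x,x')$, the set of such $(v,b)$ is large. Fix one of these pairs $(x,x')$. By H\"older's inequality there is a large set of $(b,v_1,\dots,v_m)$ for which \eqref{four} holds at every $(v_n,b)$. On this set
\[
D_\alpha:=\det\bigl(\alpha\cdot q(v_n),\ q_1(v_n-b),\ \dots,\ q_{m-1}(v_n-b)\bigr)_{1\le n\le m}\approx0.
\]

The function $D_\alpha$ is linear in $\alpha$ and analytic near the convex set $\{v_n,v_n-b\in\mathcal V\}$. We claim that it vanishes identically only for $\alpha=0$. If it vanishes, then for all small $b$ the function $\alpha\cdot q(v+b)$ lies in the span of the $q_i(v)$. Differentiating in $b$ shows that every derivative of $\alpha\cdot q$ lies in this span. Suppose that $|v|^\beta$ occurs in $\alpha\cdot q$. Since $\beta\ne0$, the power $|v|^{\beta-1}$ occurs in the first derivative, so $\beta-1$ is again one of the $\beta_i$. Repeating this produces infinitely many exponents, which is impossible. The claim and \eqref{analytic} give $\alpha\approx0$.

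Fix a suitable $x'$. Then $z(x)\approx z(x')$ on a large subset $F_1$ of $F$. By \eqref{relation}, on $F_1$ we have $U_m(x+v)\approx W_2(v)$ for some function $W_2$. Apply Cauchy--Schwarz with $x+v$ fixed. We find $v'$ such that $(x+v-v',v')\in F_1$ for all $(x,v)$ in a large subset $F_2$ of $F_1$. On $F_2$ we have $U_m\approx W_2(v')$. The part of $E_1$ over $F_2$ is the required set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sublevel}]
Let $\delta$ be the smaller of $1/2$ and the measure in question, and assume that $\delta>0$. Apply the lemma with $W=0$. Then $|\sum z_i\pi_i'(s)|\le\delta^{-C}$ on a set of $s$ of measure at least $\delta^C$. The $\pi_i'$ are linearly independent, so \eqref{analytic} gives $|z|\le\delta^{-C}$. Hence $T\le\delta^{-C}$.
\end{proof}

\section{Case $\lambda\le R^{C_0}$}\label{sec5}

We may assume that $\lambda$ is large. The $k-1$ polynomials $P_i-P_1$, $2\le i\le k$, have the same exponents $d_i$ as the $P_i$. By induction, Proposition \ref{uniform} holds for them with some exponent $c_1\le1$; if $k=1$, put $c_1=1$. Let
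\[
\Theta=\lambda^\gamma,\qquad H=\Theta/\lambda,\qquad M=2^m\asymp\Theta^{3/c_1}.
\]
Since $\lambda\le R^{C_0}$, we can fix $\gamma>0$ so small that $M\Theta^3\le\min\{\lambda,R\}$.

Split $J$ into $O(\Theta^2)$ intervals $J'$ of length at most $\Theta^{-2}$, and choose $s_{J'}\in J'$. The function $f_i$ has Lipschitz constant $O(\lambda/L_i)$, and $\lambda(H\Theta^{-2}+H^2)\lesssim\Theta^{-1}$. So \eqref{vdc} gives
\begin{equation}\label{shifted}
\fint_I|A_Jf|^2\lesssim\Theta^{-1}+\Bigl|\sum_{J'}\int\chi_H(h)\fint_I\int_{J'}\prod_ig_i(x+L_ip_i(s))\,ds\,dx\,dh\Bigr|,
\end{equation}
where $g_i(y)=f_i(y)\overline{f_i(y+L_ihp_i'(s_{J'}))}$ depends on $h$ and $J'$.

For fixed $h$ and $J'$ we replace each $g_i$ by $\E_{n_i+m}g_i$, starting with the indices $i\ge2$. Substitute $y=x+L_1p_1(s)$, and restore the range $y\in I$ at the cost $O(L_1/L_k)=O(R^{-1})$. Now $g_1(y)$ does not depend on $s$, and the induction hypothesis applies to the integral in $s$. The replacements for $i\ge2$ therefore cost $O(M^{-c_1}+R^{-1})$.

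To replace $g_1$, fix $s$. The step function $\one_I(x)\prod_{i\ge2}\E_{n_i+m}g_i(x+L_ip_i(s))$ has $O(ML_k/L_2)$ jumps, or two if $k=1$. Each jump contributes $O(L_1/M)$ to the change in the integral over $x$. After division by $|I|$ the cost is $O(M^{-1}+R^{-1})$. Summed over $J'$, all these errors are $O(\Theta^{-1})$.

For $K\in\D_{n_i+m}$, use Lemma \ref{spectrum} and the variable $u=HL_i\xi$. We obtain
\[
\fint_Kg_i=\int e\bigl(-uhp_i'(s_{J'})/H\bigr)\,d\mm_{i,K}(u)+O(MH).
\]
The measure $\mm_{i,K}$ does not depend on $h$ or $J'$. It has mass at most $1$ and is supported in $|u|\le4\Theta$. For $i=j$ it is also supported in $|u|\ge\Theta/16$. Insert this formula in \eqref{shifted} and integrate in $h$. For $s\in J'$, \eqref{scales} gives $\sum u_ip_i'(s_{J'})=\sum u_i\pi_i'(s)+O(1)$. By the decay of $\widehat{\chi_H}$,
\[
\fint_I|A_Jf|^2\lesssim\Theta^{-1}+\fint_I\int_1^2\int\one\Bigl\{\Bigl|\sum_iu_i\pi_i'(s)\Bigr|\le\Theta^{1/2}\Bigr\}\prod_id\mm_{i,K_i}(u_i)\,ds\,dx,
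\]
where $K_i=I_{n_i+m}(x+L_ip_i(s))$.

Enlarge each $\mm_{i,K}$ to a probability measure with the same restrictions on its support. Sample from all these measures independently, and fix an outcome that attains at least the expectation. This gives functions $u_i$, constant on the intervals of $\D_{n_i+m}$, with $|u_j|\ge\Theta/16$. The last integral is at most the proportion of $(x,s)\in I\times[1,2]$ for which
\begin{equation}\label{event}
\Bigl|\sum_i\pi_i'(s)u_i(x+L_ip_i(s))\Bigr|\le\Theta^{1/2}.
\end{equation}

Let $x_0$ be the left endpoint of $I$, and let $x_1,\dots,x_k$ be independent and uniform in $[0,1]$. Up to an error $O(R^{-1})$ in total variation, $x=x_0+\sum_nL_nx_n$ is uniform in $I$. By \eqref{scales},
\[
x+L_ip_i(s)=x_0+\sum_{n>i}L_nx_n+L_i(x_i+\pi_i(s))+O(L_i/R).
\]
Dropping the error term changes the value of $u_i$ with probability $O(M/R)$, as one sees by varying $x_i$. Once it is dropped, the functions $\Theta^{-1/2}u_i$ form a triangular system. By Proposition \ref{sublevel}, \eqref{event} has probability $O(\Theta^{-c}+M/R)$. This proves \eqref{single}.

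\section{Case $\lambda>R^{C_0}$}\label{sec6}

In this section $0<\delta\le1/2$. Real polynomials $Q_0,\dots,Q_k$ of degree at most $d$ are \emph{$\delta$-admissible} if their coefficients have modulus at most $1/\delta$, and every difference $Q_i-Q_j$, $i\ne j$, is nonconstant with leading coefficient of modulus at least $\delta$. For $|w|,|f_i|\le1$ put
\[
\Lambda_w(f_0,\dots,f_k)=\int_\R\int_1^2w(s)\prod_{i=0}^kf_i(x+Q_i(s))\,ds\,dx.
\]
Let $\Delta_hf(y)=f(y)\overline{f(y+h)}$, and for $h\in\R^n$ let $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_n}$. The Gowers norms satisfy
\[
\|f\|_{U^{n+1}}^{2^{n+1}}=\int_{\R^n}\Bigl|\int\Delta_hf\Bigr|^2dh,\qquad\|f\|_{U^{n+2}}^{2^{n+2}}=\int_{\R^n}\|\widehat{\Delta_hf}\|_4^4\,dh.
\]
We also use the box Cauchy--Schwarz inequality on a product of $n$ probability spaces. If $|b_j|\le1$ and $b_j$ does not depend on $h_j$, then
\begin{equation}\label{box}
\Bigl|\int g\prod_jb_j\,dh\Bigr|^{2^n}\le\iint\prod_{\omega\in\{0,1\}^n}\mathcal C^{|\omega|}g(h^\omega)\,dh^0dh^1.
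\end{equation}
Here $\mathcal C$ is conjugation and $h^\omega=(h_1^{\omega_1},\dots,h_n^{\omega_n})$. The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{pet}
Let $k\ge1$, let the $Q_i$ be $\delta$-admissible, and let all $f_i$ be supported in $[-1/\delta,1/\delta]$. If $|\Lambda_w|\ge\delta$, then $\|f_k\|_{U^n}\ge\delta^C$ for some $2\le n\le C$, where $C=C(k,d)$.
\end{lemma}

Write $\|Q\|$ for the largest modulus of a nonconstant coefficient of $Q$. Van der Corput's lemma gives
\begin{equation}\label{osc}
\Bigl|\int_Je(Q(s))\,ds\Bigr|\lesssim\|Q\|^{-1/d}\qquad\text{for intervals }J\subset[1,2].
\end{equation}

\begin{proposition}\label{inverse}
Let $Q_0=0,Q_1,\dots,Q_k$ be $\delta$-admissible, with $\|\sum\xi_iQ_i\|\ge\delta|\xi|$ for all $\xi\in\R^k$. Let $f_0$ be supported in $[-1/\delta,1/\delta]$. If $|\Lambda_w|\ge\delta$, then for some $\xi\in\R^k$,
\[
\Bigl|\int f_0(x)e\Bigl(x\sum\xi_i\Bigr)dx\Bigr|\ge\delta^C\quad\text{and}\quad\Bigl|\int_1^2w(s)e\Bigl(\sum\xi_iQ_i(s)\Bigr)ds\Bigr|\ge\delta^C,
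\]
where $C=C(k,d)$.
\end{proposition}

\begin{proof}
We use induction on $k$; the case $k=0$ is immediate. All the functions may be cut off to $[-\delta^{-C},\delta^{-C}]$. Put
\[
F_s(y)=\prod_{i<k}f_i(y-Q_k(s)+Q_i(s)),\qquad F=\int_1^2w(s)F_s\,ds.
\]
Since $\Lambda_w=\int Ff_k$, we have $\Lambda_w(f_0,\dots,f_{k-1},\overline F)=\|F\|_2^2\ge\delta^C$. By Lemma \ref{pet}, some Gowers norm of $F$ of bounded order is at least $\delta^C$. We lower this order to $2$.

Suppose that $\|F\|_{U^{n+2}}\ge\delta^C$ with $n\ge1$. There are a set $\mathcal H\subset[-\delta^{-C},\delta^{-C}]^n$ of measure at least $\delta^C$ and a measurable function $\xi(h)$ such that
\begin{equation}\label{corr}
\Bigl|\int\Delta_hF(y)e(\xi(h)y)\,dy\Bigr|\ge\delta^C\qquad(h\in\mathcal H).
\end{equation}
Remove the modulus with a unimodular factor and integrate over $\mathcal H$. In $\Delta_hF(y)$, write the factor at $y+h_1+\dots+h_n$ as an integral in $s$. Every other factor is independent of some $h_j$. Apply \eqref{box} for fixed $(y,s)$, then H\"older's inequality, and use $|w|\le1$. We find a set of $(h^0,h^1)$ of measure at least $\delta^C$ on which all $h^\omega$ lie in $\mathcal H$ and
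\[
\Bigl|\int\int_1^2\Delta_{h^1-h^0}F_s(y)e(\zeta y)\,ds\,dy\Bigr|\ge\delta^C,\qquad\zeta=\pm\sum_\omega(-1)^{|\omega|}\xi(h^\omega).
\]
In the variable $x=y-Q_k(s)$, this integral is a form for $Q_0,\dots,Q_{k-1}$ with weight $e(\zeta Q_k)$. The induction hypothesis, \eqref{osc} and the assumed linear independence give $|\zeta|\le\delta^{-C}$.

Fix a suitable $h^1$. On a subset of $\mathcal H$ of measure at least $\delta^C$ we then have $\xi(h)=\sum_j\xi_j(h)+O(\delta^{-C})$, where $\xi_j$ does not depend on $h_j$. Pigeonhole the error into a sufficiently short interval, of length $\delta^C$, and absorb it into $\xi_1$. Then \eqref{corr} holds with $\sum_j\xi_j$ in place of $\xi$ on a set of measure at least $\delta^C$. Square it and integrate over the whole cube:
\[
\iiint\Delta_h\Delta_aF(y)\,e\Bigl(-a\sum_j\xi_j(h)\Bigr)dh\,dy\,da\ge\delta^C.
\]
For fixed $(a,y)$, every factor except the one at $y+h_1+\dots+h_n$ is independent of some $h_j$. Apply \eqref{box} and H\"older's inequality, and integrate in $y$ and $a$. The result is $\int|\int\Delta_hF|^2dh\ge\delta^C$, that is, $\|F\|_{U^{n+1}}\ge\delta^C$.

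We arrive at $\|F\|_{U^2}\ge\delta^C$. Hence $|\int F(y)e(\xi_ky)\,dy|\ge\delta^C$ for some $\xi_k$. This integral is a form for $Q_0,\dots,Q_{k-1}$ with first function $f_0(x)e(\xi_kx)$ and weight $w\,e(\xi_kQ_k)$. The induction hypothesis completes the proof.
\end{proof}

We now prove \eqref{single}. Translate and rescale $x$ so that $I$ becomes $[0,1]$. The left side of \eqref{single} becomes a form $\Lambda_{\one_J}$ for the polynomials $Q_i(s)=P_i(rs)/L_k$, with $f_0$ supported in $[0,1]$. We may replace $f_j$ by $\psi f_j$ for a fixed smooth cutoff $\psi$. Substitute $y=x+Q_j(s)$, so that $\psi f_j$ becomes the first function. The $P_i$ are fixed and linearly independent. Hence the polynomials $Q_i-Q_j$ satisfy the hypotheses of Proposition \ref{inverse} whenever $\delta\le R^{-C'}$, for some constant $C'$.

Let $\delta$ be the smaller of $R^{-C'}$ and the left side of \eqref{single}, which we may assume is nonzero. Proposition \ref{inverse} and \eqref{osc} give a frequency $|\xi|\le\delta^{-C}$ with $|\widehat{\psi f_j}(\xi)|\ge\delta^C$. After the rescaling, $f_j$ has a primitive of size $O(1/\lambda)$, so $|\widehat{\psi f_j}(\xi)|\lesssim(1+|\xi|)/\lambda$. Therefore $\delta\lesssim\lambda^{-c}$. If $C_0=2C'/c$ and $l_0$ is large, then $\lambda>R^{C_0}$ forces $\delta<R^{-C'}$, and \eqref{single} follows.

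This completes the proofs of Propositions \ref{uniform} and \ref{weighted}, and of Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm2}}\label{sec7}

Take $\star=0$, let $\beta$ be as in Proposition \ref{positive}, and put $\eta=\beta^4$. After translating $E$, Frostman's lemma \cite[Theorem 8.8]{Mat} gives a probability measure $\mu$ with compact support $E_0\subset E\cap[0,1)$ and $\mu(I)\le C_\mu|I|^{1-\eta}$ for all intervals $I$. With $N=1$ we have $\rho_n\le C_\mu2^{\eta n}$.

Fix any $l_*\ge l_0+a_0$. If $T$ is large enough, \eqref{growth} holds for each $n^0=d_il_*-a_0$. So there is $l\ge l_*$ such that \eqref{lower} holds for all large $m$. For each such $m$ we get $x\in E_0$ and $t\in[r,2r]$ with
\[
\operatorname{dist}(x+P_i(t),E_0)\le2^{-m}L_i\qquad(1\le i\le k).
\]
By compactness $E_0$ contains \eqref{pattern} with $r\le t\le2r$. Since $r\le2^{-l_*}$ and $l_*$ is arbitrary, the theorem follows. \qed

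\section{Proof of Theorem \ref{thm3}}\label{sec8}

Suppose that $k=2$ and that $\PP$ is not separated at $\star$. Then $P_1$, $P_2$ and $P_1-P_2$ have the same order or degree there. So $P_2/P_1$ tends to a finite limit $\theta\ne0,1$ as $t\to\star$. After relabelling the three points and reflecting the line, we may assume that $0<\theta<1$, and that $P_1(t)>0$ for positive $t$ near $\star$. We write a pattern as $x$, $y=x+P_1(t)$, $z=x+P_2(t)$.

\subsection{The examples}
Appendix \ref{appB} proves the following variant of Behrend's construction \cite{Beh}, in which $\theta$ need not be rational.

\begin{lemma}\label{digits}
For $0<\theta<1$ and $\eta>0$ there are arbitrarily large integers $q$ and sets $D\subset\{0,\dots,q-1\}$ with $|D|\ge q^{1-\eta}$ such that
\[
a,b,c\in D,\quad|c-(1-\theta)a-\theta b|\le3\qquad\Longrightarrow\qquad a=b=c.
\]
\end{lemma}

Given such pairs $(q_j,D_j)$, build a Cantor set from $E_0=[0,\ell_0]$. To form $E_j$, cut each interval of $E_{j-1}$ into $q_j$ equal parts, of length $\ell_j$, and keep the closed parts indexed by $D_j$. Suppose that $x,y,z\in E_j$ lie in one interval of $E_{j-1}$ but not in one interval of $E_j$. Then
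\begin{equation}\label{apart}
|z-(1-\theta)x-\theta y|>2\ell_j\ge(2/q_j)|y-x|.
\end{equation}
For a pattern, the left side equals $|P_2(t)-\theta P_1(t)|$.

Let $\star=0$. As there is no common positive zero, a pattern of small diameter has small $t$. So there is a function $\omega(\ell)$, tending to $0$ with $\ell$, such that patterns of diameter at most $\ell$ satisfy $|P_2(t)-\theta P_1(t)|\le\omega(\ell)|y-x|$.

For (i), choose pairs with $\log|D_j|/\log q_j\to1$. Take $\ell_0$ small, and repeat each pair so often that $\omega(\ell_{j-1})\le2/q_j$ for all $j$ and $\log q_{j+1}=o(\log(1/\ell_j))$. By \eqref{apart}, $\bigcap E_j$ contains no pattern with $t>0$. By the mass distribution principle it has dimension $1$.

For (ii), use the same pair $(q,D)$ at every step. If $\star=0$, take $N=1$ and a small $\ell_0$ with $\omega(\ell_0)\le2/q$. The set $E_n$ has measure at least $\ell_0q^{-\eta n}$. By \eqref{apart} every pattern in it has $|P_1(t)|\le q^{-n}$, so $t\lesssim q^{-n/d}$. If $\star=\infty$, take $\ell_0=N$, so that $|E_n|\ge q^{-\eta n}N$. For $t\ge t_1(q)$ we have $|P_2-\theta P_1|\le(2/q)|P_1|$. So every pattern in $E_n$ has $t\le t_1(q)$ or $|P_1(t)|\le Nq^{-n}$, and for large $N$ this gives $t\lesssim q^{-n/d}N^{1/d}$. In both cases $\delta(\eps)\lesssim_\eta\eps^{1/(\eta d)}$, and $\eta$ is arbitrary.

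\subsection{The lower bound}
Let $S\subset[0,N]$ with $|S|\ge\eps N$, and put $Q=\exp(C\log^C(2/\eps))$. For (iii) it suffices to find a pattern with $t\ge1/Q$ when $\star=0$, and with $t\ge N^{1/d}/Q$ when $\star=\infty$ and $N\ge Q$. We then use $\star=\infty$ for $N\ge Q$ and $\star=0$ otherwise. At a point where $\PP$ is separated, Section \ref{sec2} already gives more. So we keep the assumptions made at the start of this section.

The main term comes from the corners theorem of Jaber, Liu, Lovett, Ostuni and Sawhney \cite[Theorem 1.1]{JLLOS}. For a finite abelian group $\mathbb G$, it says that a subset of $\mathbb G^2$ containing no corner $(i,j),(i+v,j),(i,j+v)$ with $v\ne0$ has density $O(\exp(-c(\log|\mathbb G|)^c))$. We combine it with Varnavides' averaging argument.

\begin{lemma}\label{linear}
Let $\sigma=\exp(-C_1\log^{C_1}(2/\eps))$, with $C_1$ large. If $W\subset[0,1]$ and $|W|\ge\eps/32$, then the pairs $X<Z$ with $X,\,Z,\,X+(Z-X)/\theta\in W$ have measure at least $4\sigma$.
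\end{lemma}

\begin{proof}
Intersecting $W$ with a suitable reflection of itself, we get a symmetric subset $W'$ of measure $\alpha\gtrsim\eps^2$. By the corners theorem in $\Z/3n\Z$, there is $n$ with $\log n\lesssim\log^C(2/\eps)$ such that every subset of $\{1,\dots,n\}^2$ of density at least $\alpha/4$ contains a corner. For $(x,h)\in[-1,1]\times[0,1/(2n)]$ consider the set of $(i,j)$ with $x+(i+\theta j)h\in W'$. Its mean density is $\alpha/2$, so it contains a corner for a set of $(x,h)$ of measure at least $\alpha/(4n)$. A corner gives a triple as in the lemma, apart from the order of $X$ and $Z$, with $X=x+(i+\theta j)h$ and $Z=X+\theta vh$. There are at most $2n^3$ corners, and for each of them the map $(x,h)\mapsto(X,Z)$ has Jacobian of modulus at least $\theta$. So the pairs have measure at least $\theta\alpha/(8n^4)$. By symmetry, half of them satisfy $X<Z$.
\end{proof}

\emph{Step 1: coordinates.} Near $\star$ we have $P_2=\Gamma(P_1)$, where $\Gamma$ has a convergent Puiseux expansion. Put $\Gamma_0(u)=\theta u$ and
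\[
\Gamma_\kappa(u)=\kappa^{-1}\log(1-\theta+\theta e^{\kappa u})=\theta u+\tfrac12\kappa\theta(1-\theta)u^2+\cdots.
\]
These curves are known obstructions to smoothing \cite{CZ,HL}. If $\star=\infty$, let $\kappa=0$. If $\star=0$, choose $\kappa$ so that $\Gamma-\Gamma_\kappa$ has no $u^2$ term. The function $\Gamma$ is algebraic and nonlinear, whereas $\Gamma_\kappa$ is linear or transcendental. So $\Gamma-\Gamma_\kappa$ has a leading term $c_*u^\nu$ with $c_*\ne0$. Here $0<\nu<1$ if $\star=\infty$, while $\nu>1$ and $\nu\ne2$ if $\star=0$.

Let $\lambda=2^m\asymp\sigma^{-C_2}$ with $C_2$ large. The constants in Steps 1 and 2 do not depend on $C_2$. Let $I=[x_0,x_0+\ell]$ be an interval with $\tau:=\ell^{\nu-1}\le\lambda^{-2}$. Let $\phi$ be the affine function of $e^{\kappa x}$ (of $x$, if $\kappa=0$) with $\phi(x_0)=0$ and $\phi(x_0+\ell)=1$. Then
\[
\phi(x+\Gamma_\kappa(y-x))=(1-\theta)\phi(x)+\theta\phi(y).
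\]
In the variables $X=\phi(x)$, $Y=\phi(y)$, $Z=\phi(z)$, the relation $z=x+\Gamma(y-x)$ therefore reads
\begin{equation}\label{Phi}
Z=\Phi(X,Y)=(1-\theta)X+\theta Y+c_*\tau(Y-X)^\nu+O(\sigma^{-C}\tau^{1+c}).
\end{equation}
This holds in $C^3$ for $|X|,|Y|\le6/\theta$ and $Y-X\ge\sigma/2$. Let $Y=\Psi(X,Z)$ be the solution of \eqref{Phi}. Let $I_1\times I_2\subset[-1,2]^2$ be a square of side $\sigma$ on which $Z-X\ge\sigma$, and put
\[
\TT(f_0,f_1,f_2)=\int_{I_1\times I_2}f_0(X)f_1(\Psi(X,Z))f_2(Z)\,dX\,dZ.
\]
By \eqref{Phi}, the function $a(X,Z)=\Phi_X(X,\Psi(X,Z))$ equals $1-\theta-c_*\nu\tau((Z-X)/\theta)^{\nu-1}$ up to $O(\sigma^{-C}\tau^{1+c})$ in $C^2$. As $\nu\ne0,1,2$, on the square we have
\begin{equation}\label{curv}
a\asymp1,\qquad|\partial_Za|+|\Phi_{XX}|\le\sigma^{-C}\tau,\qquad|\partial_X\partial_Z\log a|\ge\sigma^C\tau.
\end{equation}

\emph{Step 2: smoothing.} We claim that for $|f_i|\le1$,
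\begin{equation}\label{smooth2}
|\TT(f_0,f_1,f_2-\Pi^{\lambda/\tau}f_2)|\lesssim\sigma^{-C}\lambda^{-c}.
\end{equation}
It suffices to bound $\TT$ by $\sigma^{-C}\lambda_1^{-c}$ when $f_2$ has frequency about $\lambda_1/\tau$, where $\lambda_1\ge\lambda$. Put $\Theta=\lambda_1^{1/10}$ and $H=\Theta/\lambda_1$. Change to the variables $(X,Y)$, remove $f_1$ by Cauchy--Schwarz, apply \eqref{vdc} in $X$, and change back. By \eqref{curv}, up to an error $O(\sigma^{-C}/\Theta)$, $|\TT|^2$ is at most a constant times
\[
\Bigl|\int\chi_H(h)\int_{I_1\times I_2}f_0(X)\overline{f_0(X+h)}\,f_2(Z)\overline{f_2(Z+ha(X,Z))}\,w(X,Z)\,dX\,dZ\,dh\Bigr|,
\]
where $w=\Phi_Y$ is bounded and Lipschitz. Split $I_2$ into about $\Theta^2$ equal intervals $K$, with centres $Z_K$. On $K$ replace $Z$ by $Z_K$ in $a$ and $w$, and apply Lemma \ref{spectrum} to $f_2$. This gives measures $\mm_K$ supported in $|\xi|\asymp\lambda_1/\tau$, and the error is again $O(\sigma^{-C}/\Theta)$. Now apply Cauchy--Schwarz in $(X,h)$. Up to the same error, $|\TT|^4$ is at most a constant times the average over $K,K'$ of
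\[
\iiint_{X\in I_1}\widehat{\chi_H}\bigl(\xi a(X,Z_K)-\xi'a(X,Z_{K'})\bigr)\,dX\,d\mm_K(\xi)\,d\mm_{K'}(\xi').
\]
The integrand is $O(1/\Theta)$ unless $a(X,Z_K)/a(X,Z_{K'})$ is within $O(\tau\Theta^{-1/2})$ of $\xi'/\xi$. By \eqref{curv}, this ratio has $X$-derivative of modulus $\gtrsim\sigma^C\tau|Z_K-Z_{K'}|$. Treating the pairs with $|Z_K-Z_{K'}|\le\Theta^{-1/4}$ trivially, we get $|\TT|^4\lesssim\sigma^{-C}\Theta^{-1/4}$. This proves \eqref{smooth2}.

\emph{Step 3: the choice of $I$.} Take $N$ and $\mu$ as in the proof of Theorem \ref{thm1}. Apply Lemma \ref{entropy} with $\beta=c_0/m$, where $c_0$ is a small constant, and $T=\lceil\beta^{-4}\log(2/\eps)\rceil$. Use $n^0=\lceil2\nu m/(\nu-1)\rceil$ if $\star=0$, and $n^0=\lceil\nu n_*\rceil$ if $\star=\infty$. We obtain $n\in[n^0,n^0+dT)$ with $\mu(B_n)\lesssim\beta$. Define $\ell$ by $\lambda\ell^\nu=2^{-n}$. Note that $T$ is at most a power of $\log(2/\eps)$, up to a constant. If $\star=0$, then $2^{-CT}\le\ell\le1$ and $\tau\le\lambda^{-2}$. If $\star=\infty$, then $2^{-CT}N\le\ell\le N$, and $\tau\le\lambda^{-2}$ because $N\ge Q$.

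Call $K\in\D_n$ \emph{good} if $\mu(K\setminus B_n)\ge(1-\sqrt\beta)\mu(K)>0$. On a good interval $\rho_n\ge\beta$. As in \eqref{flat}, $\rho_{n+3m}\ge\rho_n/2$ outside a proportion $O(\sqrt{c_0})$ of it. Outside this exceptional set,
\[
F:=\E_{n+3m}\one_S\ge\eps\beta/4.
\]
The good intervals carry at least half of $\mu$. So the union $U$ of their middle halves has measure at least $\eps N/8$. Choose $I$ of length $\ell$ with $|U\cap I|\ge\eps\ell/16$. Then $W=\phi(U\cap I)$ has measure at least $\eps/32$.

\emph{Step 4: counting.} Apply Lemma \ref{linear} to $W$, and discard the pairs with $Z-X<3\sigma$. Some square of side $\sigma/2$ contains a set of the remaining pairs of measure $\gtrsim\sigma^3$. Let $I_1\times I_2$ be its concentric double. Let $g=\one_S\circ\phi^{-1}$ and $\tilde g=F\circ\phi^{-1}$, both cut off to $[-6/\theta,6/\theta]$.

The relevant good intervals have images under $\phi$ of length close to $\tau\lambda$. Perturb both coordinates of one of our pairs $(X,Z)$ at random, by at most $\theta\tau\lambda/100$. By \eqref{Phi}, the three points $X$, $\Psi(X,Z)$ and $Z$ remain in images of good intervals. Each of them falls in the image of the exceptional set with probability $O(\sqrt{c_0})$. For small $c_0$, averaging gives
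\begin{equation}\label{main2}
\TT(\tilde g,\tilde g,\tilde g)\gtrsim(\sigma\eps\beta)^3.
\end{equation}

The function $\one_S-F$ has mean zero on the intervals of $\D_{n+3m}$, which have length $\ell\tau/\lambda^2$. Hence $g-\tilde g$ has a primitive of size $O(\tau/\lambda^2)$, and $\Pi^{\lambda/\tau}(g-\tilde g)=O(1/\lambda)$. Moreover $\Pi^{\lambda/\tau}\tilde g(\Phi(X,Y))$ has Lipschitz constant $O(\lambda/\tau)$. Integrating by parts in $X$, and then in $Y$, we get
\[
\TT(g,g,\Pi^{\lambda/\tau}g)=\TT(\tilde g,\tilde g,\Pi^{\lambda/\tau}\tilde g)+O(1/\lambda).
\]
By \eqref{smooth2}, $\TT(g,g,g)$ differs from the left side of \eqref{main2} by $O(\sigma^{-C}\lambda^{-c})$. It is therefore positive if $C_2$ is large. So $S$ contains a pattern with $P_1(t)\gtrsim\sigma\ell$ and $t$ near $\star$. Then $t\gtrsim\sigma\ell$ if $\star=0$, and $t\gtrsim(\sigma\ell)^{1/d}$ if $\star=\infty$. This proves (iii). \qed

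\appendix

\section{Proof of Lemma \ref{pet}}\label{appA}

We follow the PET induction of Bergelson and Leibman \cite{BL}. Choose $b\ne k$ to maximize $\deg(Q_k-Q_b)$, and substitute $x\mapsto x-Q_b(s)$. After renumbering, $Q_0=0$ and $Q_k$ has maximal degree. The \emph{type} of such a family is $(t_d,\dots,t_1)$, where $t_j$ counts the distinct leading coefficients among its members of degree $j$.

Suppose that $\deg Q_k\ge2$. Extend $w$ by zero and apply Cauchy--Schwarz in $x$ to remove $f_0$. For a set of $h\in[-1,1]$ of measure at least $\delta^C$,
\[
\Bigl|\iint w(s)\overline{w(s+h)}\prod_{i\ge1}f_i(x+Q_i(s))\overline{f_i(x+Q_i(s+h))}\,ds\,dx\Bigr|\ge\delta^C.
\]
When $Q_i$ is linear, merge its two factors into one function of $x+Q_i(s)$. Consider a difference of two of the remaining polynomials. Its leading coefficient, as a polynomial in $s$ over $\R[h]$, is either an earlier leading coefficient or has the form $\alpha+\alpha'h$ with $|\alpha'|\ge\delta$. So we can fix $h$ such that all these coefficients have modulus at least $\delta^C$. The new family is then $\delta^C$-admissible.

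Subtract from the whole family a polynomial $Q_b(s)$, $b\ge1$, of least degree. If $Q_1,\dots,Q_k$ all have the same degree, take $Q_b$ with leading coefficient different from that of $Q_k$, when this is possible. The polynomial $Q_k(s+h)-Q_b(s)$ carries $\overline{f_k}$, and it has maximal degree in the resulting family. This is clear unless all the degrees and leading coefficients agree. In that case all degrees drop, and the degree of this polynomial drops by exactly one, by the choice of $h$.

The entries of the type above $\deg Q_b$ are unchanged, and the entry at $\deg Q_b$ decreases. So the type decreases lexicographically, while the size of the family at most doubles. By K\"onig's lemma, after a number of steps bounded in terms of $k$ and $d$ we reach a linear family. Its last function is $f_k$ or $\overline{f_k}$.

It remains to treat $Q_i(s)=a_is+b_i$. Translate $(x,s)$ by $z_*(1,0)+\sum_{i<k}z_i(-a_i,1)$, and average over $z\in[0,1]^{k+1}$. The weight does not depend on $z_*$, and for $i<k$ the $i$th function does not depend on $z_i$. Apply \eqref{box} and H\"older's inequality. Since $\delta^C\le|a_k-a_i|\le\delta^{-C}$, we get
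\[
\int_{|h|\le\delta^{-C}}\Bigl|\int\Delta_hf_k\Bigr|\,dh\ge\delta^C,\qquad h\in\R^{k+1}.
\]
Cauchy--Schwarz gives $\|f_k\|_{U^{k+2}}\ge\delta^C$. \qed

\section{Proof of Lemma \ref{digits}}\label{appB}

Fix a large integer $m$. Constants here may depend on $\theta$ and $m$, and $\tau>0$ is small. Let $p(X)=\sum_{j\le n}p_jX^j\in\Z[X]$ have a root $\alpha\in(0,1)$, and write $p(X)=(X-\alpha)\sum_{j<n}g_jX^j$. For $0<\omega\le\tau$ define
\[
\psi_{\omega,\alpha}(a)=\sum_{j<n}g_j\{\omega\theta^ja\},
\]
where braces denote the fractional part. Put $\epsilon_0=(10\sum|p_j|)^{-1}$. We use one of two finite families of these functions.

If $\theta$ is algebraic, let $p$ be its minimal polynomial and $\alpha=\theta$. Take $q=\lceil\tau^{-1-m/3}\rceil$ and the frequencies $\omega_i=\epsilon_0\tau^{-i/3}/q$, $0\le i\le m$.

If $\theta$ is transcendental, we use a theorem of Davenport and Schmidt \cite{DS}: the uniform exponent of simultaneous rational approximation to $\theta,\dots,\theta^{2m}$ is at most $1/m$. In particular, there are arbitrarily large integers $q$ such that no integer $1\le u\le q$ has all of $u\theta,\dots,u\theta^{2m}$ within $q^{-2/m}$ of integers. Take such a $q$, and let $\omega=\tau=q^{-5/m}$. Let $n=2m+1$ and $p(X)=\prod_{i=1}^n((n+1)X-i)$, and use all $n$ roots $\alpha$.

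Partition $\{0,\dots,q-1\}$ into $O(\tau^{-3})$ classes, with the following properties on each class. Every $\{\omega\theta^ja\}$, $0\le j\le n$, varies by at most $\epsilon_0$. The functions $\{\omega p(\theta)a\}$, $\sum\psi^2$ and $\sum\alpha\psi^2$ vary by at most $\tau$, where the sums run over our family. The first of these three functions vanishes in the algebraic case.

Let $a,b,c$ lie in one class, with $|c-(1-\theta)a-\theta b|\le3$. Put $v_j=\{\omega\theta^jb\}-\{\omega\theta^ja\}$. We have
\[
\{\omega\theta^jc\}-\{\omega\theta^ja\}=v_{j+1}+O(\tau)\quad(j<n),\qquad\sum_jp_jv_j=O(\tau).
\]
Indeed, these relations hold modulo $1$, and all their terms are small. Since $\sum g_jv_{j+1}=\alpha\sum g_jv_j+\sum p_jv_j$, it follows that $\psi(c)=(1-\alpha)\psi(a)+\alpha\psi(b)+O(\tau)$. Therefore
\[
\sum\alpha(1-\alpha)(\psi(b)-\psi(a))^2=\sum\bigl((1-\alpha)\psi(a)^2+\alpha\psi(b)^2-\psi(c)^2\bigr)+O(\tau)=O(\tau).
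\]
So $\psi(b)-\psi(a)=O(\sqrt\tau)$ for every $\psi$ in the family. We deduce that $|b-a|\lesssim\tau^{-1/2}$.

In the algebraic case, suppose that $\omega_i|b-a|\le\epsilon_0$; this holds for $i=0$. Then $v_j=\omega_i\theta^j(b-a)$, so $\psi(b)-\psi(a)=p'(\theta)\omega_i(b-a)$. As $p'(\theta)\ne0$, we get $\omega_i|b-a|\lesssim\sqrt\tau$, and hence $\omega_{i+1}|b-a|\le\epsilon_0$ if $i<m$. At $i=m$ we obtain the claim, since $\omega_m\asymp\tau$.

In the transcendental case the polynomials $p(X)/(X-\alpha)$ form a basis of the polynomials of degree less than $n$. So $v_j=O(\sqrt\tau)$ for $j\le2m$. The integer $u=\omega(b-a)-v_0$ satisfies $|u|\le q$, and each $u\theta^j$ with $j\le2m$ is within $O(\sqrt\tau)$ of an integer. The choice of $q$ forces $u=0$, and the claim follows.

Let $D$ be the largest intersection of a class with a residue class modulo $\lceil1/\tau\rceil$. For $a,b,c\in D$ as above, the claim gives $a=b$. Then $|c-a|\le3$, so $c=a$. Finally $|D|\gtrsim\tau^4q\gtrsim q^{1-20/m}$, which suffices for $m>20/\eta$ and large $q$. \qed

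\begin{thebibliography}{99}

\bibitem{BK} L. Becker and B. Krause, \emph{On multi-linear maximal operators along homogeneous curves}, arXiv:2508.09080.

\bibitem{Beh} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. USA 32 (1946), 331--332.

\bibitem{BL} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996), 725--753.

\bibitem{Bou} J. Bourgain, \emph{A nonlinear version of Roth's theorem for sets of positive density in the real line}, J. Analyse Math. 50 (1988), 169--181.

\bibitem{CCW} A. Carbery, M. Christ and J. Wright, \emph{Multidimensional van der Corput and sublevel set estimates}, J. Amer. Math. Soc. 12 (1999), 981--1015.

\bibitem{CGL} X. Chen, J. Guo and X. Li, \emph{Two bipolynomial Roth theorems in $\R$}, arXiv:2008.13011.

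\bibitem{CLS} S. S. Choudhary, C.-W. Liang and C.-Y. Shen, \emph{A curved three-point pattern problem for fractal sets on the real line}, arXiv:2604.25561.

\bibitem{CDR} M. Christ, P. Durcik and J. Roos, \emph{Trilinear smoothing inequalities and a variant of the triangular Hilbert transform}, Adv. Math. 390 (2021).

\bibitem{CZ} M. Christ and Z. Zhou, \emph{A class of singular bilinear maximal functions}, J. Funct. Anal. 287 (2024).

\bibitem{DS} H. Davenport and W. M. Schmidt, \emph{Approximation to real numbers by algebraic integers}, Acta Arith. 15 (1969), 393--416.

\bibitem{DGR} P. Durcik, S. Guo and J. Roos, \emph{A polynomial Roth theorem on the real line}, Trans. Amer. Math. Soc. 371 (2019), 6973--6993.

\bibitem{DR} P. Durcik and J. Roos, \emph{A new proof of an inequality of Bourgain}, 2024.

\bibitem{FGP} R. Fraser, S. Guo and M. Pramanik, \emph{Polynomial Roth theorems on sets of fractional dimensions}, Int. Math. Res. Not. (2022).

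\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012), 1001--1059.

\bibitem{Hong} G.-D. Hong, \emph{Polynomial Szemer\'edi for sets with large Hausdorff dimension on the Torus}, arXiv:2507.14407.

\bibitem{HL} M. Hsu and F. Y.-H. Lin, \emph{Smoothing inequalities for corner-type bilinear averages: geometric characterization and applications}, arXiv:2410.15791.

\bibitem{JLLOS} M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney, \emph{Quasipolynomial bounds for the corners theorem}, Proc. FOCS 2025; arXiv:2504.07006.

\bibitem{Kel} T. Keleti, \emph{A 1-dimensional subset of the reals that intersects each of its translates in at most a single point}, Real Anal. Exchange 24 (1998/99), 843--844.

\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan and J. Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.

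\bibitem{Kra} B. Krause, \emph{A non-linear Roth theorem for fractals of sufficiently large dimension}, arXiv:1904.10562.

\bibitem{KMPW} B. Krause, M. Mirek, S. Peluse and J. Wright, \emph{Polynomial progressions in topological fields}, arXiv:2210.00670.

\bibitem{KOS} B. Kuca, T. Orponen and T. Sahlsten, \emph{On a continuous S\'ark\"ozy-type problem}, Int. Math. Res. Not. (2023).

\bibitem{LP} I. {\L}aba and M. Pramanik, \emph{Arithmetic progressions in sets of fractional dimension}, Geom. Funct. Anal. 19 (2009), 429--456.

\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{Pel19} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. 168 (2019), 749--774.

\bibitem{Pel20} S. Peluse, \emph{Bounds for sets with no polynomial progressions}, Forum Math. Pi 8 (2020), e16.

\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).

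\bibitem{Zhu} J. Zhu, \emph{A quadratic Roth theorem for sets with large Hausdorff dimensions}, arXiv:2410.09716.

\end{thebibliography}

\end{document}
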